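\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\bc}{\mathbb C}
\newcommand{\bz}{\mathbb Z}
\newcommand{\bq}{\mathbb Q}
\newcommand{\br}{\mathbb R}
\newcommand{\bff}{\mathbb F}
\newcommand{\bp}{\mathbb P}
\newcommand{\co}{\mathcal O}
\newcommand{\cc}{\mathcal C}
\newcommand{\cv}{\mathcal V}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\newtheorem{theorem}{Theorem}
\newcommand{\step}[2]{\medskip\noindent{\bf Step #1.} {\it #2}}

\begin{document}
\title{Classification of Picard lattices of\\ algebraic surfaces over finite fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Given any hyperbolic lattice $S$, we construct, over all but finitely many
finite fields, a simply connected surface of general type with Picard lattice $S$.
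We prove that $S$ is the Picard lattice of a surface over $\overline{\bff}_p$
satisfying the Tate conjecture if and only if its Gram matrix has even corank
modulo $2$. The construction also gives all hyperbolic lattices as geometric
Picard lattices over $\bq$ and $\bff_p(t)$, and all negative definite lattices as
exceptional lattices of isolated hypersurface singularities.
\end{abstract}

\section{Introduction}
\label{sec1}

Let $X$ be a surface over a field $k$, and $\overline X=X\otimes\overline k$.
Unless stated otherwise, surfaces are non-singular, projective and geometrically
connected. The {\it Picard lattice} $S_X$ is the group $\Pic X$ modulo numerical
equivalence, with the intersection form. By the Hodge index theorem it is
{\it hyperbolic}: integral, non-degenerate and of signature $(1,r-1)$.
It may be even or odd. For a lattice $S$, we denote by $l_2(S)$ the minimal number
of generators of the $2$-part of the discriminant group $S^\ast/S$. This is
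the corank of a Gram matrix of $S$ modulo $2$.

For K3 surfaces, much is known about which lattices occur. Over $\bc$ the answer
is given in terms of discriminant forms \cite{Nik1}, and it includes all even
hyperbolic lattices of rank at most $10$, see \cite{Mor}. For supersingular K3
surfaces, see \cite{RS}. Nikulin \cite{Nik3} classified the main parts of negative
definite Picard lattices of K\"ahlerian K3 surfaces with large symplectic groups.
That paper is our starting point. We ask for the list of Picard lattices
when the surface is arbitrary. Huang, Huh, Micha{\l}ek, Wang and Wang \cite{HH}
determined, up to a rational multiple, the intersection matrices of the hyperplane
classes on surfaces in products of projective spaces. Here we prescribe
the whole Picard group and its exact integral form.

Our main subject is the case of finite fields, where the Hodge index theorem is not
the only restriction. We show that {\it the Picard lattices of surfaces over
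$\overline{\bff}_p$ satisfying the Tate conjecture are exactly the hyperbolic lattices
$S$ with even $l_2(S)$.} This holds for every prime $p$, including $p=2$ and the divisors
of $\det S$. Over the ground field itself there is no restriction: {\it every
hyperbolic lattice $S$ is the Picard lattice of a surface over $\bff_q$ for all
$q>q_0(S)$.} The existence statements are unconditional. The Tate conjecture
enters only in excluding odd $l_2(S)$.

To each $S$ we attach a lattice polytope in $\br^3$ whose edge lengths are products
of suitable vectors of $S$. Our surfaces are hypersurfaces with this Newton polytope.
They are simply connected and have ample canonical class. When their geometric Picard
lattice is $S$, their Mori cone is simplicial. In contrast, only finitely many
lattices of rank at least $3$ belong to complex K3 surfaces with polyhedral Mori cone,
see \cite{Nik2}.

The construction of the polytope is the main new point. Picard numbers of very
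general complex hypersurfaces in toric threefolds were studied by Bruzzo and Grassi
\cite{BG}. Over finite fields we use monodromy, as de Jong and Katz \cite{dJK}
did for surfaces in $\bp^3$, and we compute it by the method of moments of Larsen and
Katz \cite{Katz}.

Section \ref{sec2} collects the known results that we use.

Section \ref{sec3} contains the classification (Theorem \ref{th1}) and its proof.
It ends with the consequences for other fields (Theorem \ref{th2}) and for negative
definite lattices (Theorem \ref{th3}).

Section \ref{sec4} has two tables: a summary and a worked example.

We do not settle the finitely many fields with $q\le q_0(S)$, and we do not
prescribe a group of automorphisms together with the lattice.

\section{On toric hypersurfaces and monodromy.\\ A reminder.}
\label{sec2}

For toric varieties we refer to \cite{Dan} and \cite{Kh}. Let
$$
\Delta=\{m\in\br^3\ |\ \langle m,v_j\rangle\ge -c_j,\ j\in J\}
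$$
be a simple lattice polytope with facets $\Delta_j$. Assume that it contains $0$ and the
three unit vectors, and that
\begin{equation}
v_i,v_j \text{ are part of a basis of } \bz^3 \text{ if } \Delta_i,\Delta_j
\text{ are adjacent.}
\label{unimod}
\end{equation}
Let $W$ be the toric threefold of $\Delta$ over $\bz$, with the open torus
$T=\mathbb G_m^3$ and the boundary divisors $W_j$. By \eqref{unimod}, outside the
$T$-fixed points $W$ is smooth and its boundary has normal crossings.

Laurent polynomials $F$ with exponents in $\Delta$ are the sections of the ample
line bundle $\co(\sum c_jW_j)$. They form an affine space $A$ over $\bz$. We call $F$
{\it regular} at a point of $W$ if the four sections $F$,
$x_i\partial F/\partial x_i$ do not all vanish there. The everywhere regular $F$ form an
open subscheme $B\subset A$. Every face of $\Delta$ contains a unimodular simplex of the
same dimension. Hence non-regularity at a point of a $d$-dimensional orbit means $d+1$
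independent linear conditions, and all fibres of $B\to\Spec\bz$ are non-empty.

For $F\in B(k)$, the zero locus $X=X_F\subset W$ misses the fixed points and is
transversal to the other orbits. So $X$ and the curves $D_j=X\cap W_j$ are
non-singular, and $D=\sum D_j$ has normal crossings. Being ample divisors in $W$ and
$W_j$, both $X$ and $D_j$ are geometrically connected. For $i\ne j$, the number
$D_i\cdot D_j$ is the lattice length of the edge $\Delta_i\cap\Delta_j$, and it is
$0$ if there is no such edge. Moreover,
\begin{equation}
\dv x^m=\sum\langle m,v_j\rangle D_j,\qquad X|_X\sim\sum c_jD_j,\qquad
K_X\sim\sum(c_j-1)D_j,
\label{divisors}
\end{equation}
and $p_g(X)$ is the number of interior lattice points of $\Delta$. In any
characteristic, $H^i(W,\co(-\nu X))=0$ for $i=1,2$ and $\nu\ge0$. Therefore
\begin{equation}
H^1(X,\co_X)=H^1(X,\co_X(-X))=0.
\label{vanish}
\end{equation}
The forms $dx_i/x_i$ give the exact sequence
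\begin{equation}
0\to\co_X(-X)\to\co_X^3\to\Omega^1_X(\log D)\to0.
\label{logseq}
\end{equation}
Over $\bc$ we have
\begin{equation}
\pi_1(X\setminus D)\cong\pi_1(T)=\bz^3.
\label{pi1}
\end{equation}
For general $F$ this is the Lefschetz theorem for the quasi-projective threefold $T$,
see \cite[Part II, 1.2]{GM}. It then holds for all $F\in B(\bc)$, since the pairs
$(X_F,D)$ are diffeomorphic.

We also use four facts on $\ell$-adic monodromy. The prime $\ell$ is always
invertible on the base.

\medskip\noindent
(M1) (Deligne \cite[3.3.1, 3.4.1]{Del2}.) Let $\mathcal U$ be a lisse
$\bq_\ell$-sheaf, pure of weight $0$, on a smooth geometrically connected variety
$Y$ over $\bff_p$. Its geometric monodromy representation is semisimple, and the
dimension of the space of invariants is
$$
\limsup_{q=p^\nu\to\infty}\ \Bigl|q^{-\dim Y}\sum_{y\in Y(\bff_q)}
\tr({\rm Frob}_y|\,\mathcal U)\Bigr|.
$$
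For the cohomology of a smooth projective family, semisimplicity also holds in
characteristic $0$, see \cite[4.2.6]{Del1}.

\medskip\noindent
(M2) (Picard--Lefschetz \cite[Exp.~XV]{SGA}.) Let $k$ be algebraically closed, of any
characteristic. Consider a proper flat family of relative dimension $2$ over $k[[u]]$
which is smooth outside one point of the special fibre. Assume that its equation at this
point is $z_1z_2+z_3^2+\lambda z_3+\mu=0$, where $\lambda,\mu\in uk[[u]]$ and
$z^2+\lambda z+\mu$ is separable and irreducible over $k((u))$. Then the image of
inertia on $H^2$ of the geometric generic fibre is generated by a reflection.

\medskip\noindent
(M3) (Chebotarev \cite[9.7]{KS}.) Let $R=\bff_p$ or $\bz[1/N]$, and let $Y$ be smooth
of finite type over $R$ with geometrically connected fibres. Take a finite \'etale Galois
cover of $Y$ with group $H$ whose geometric monodromy on every fibre is the same
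normal subgroup $H_0$. Then for every sufficiently large finite field $\bff_q$ over $R$,
the Frobenius classes of points of $Y(\bff_q)$ cover a whole coset of $H_0$.

\medskip\noindent
(M4) (Serre \cite[10.6]{Ser}; see also Terasoma \cite{Ter}.) Let $Y$ be a non-empty open
subset of an affine space over a Hilbertian field $k$. For every $\ell$-adic
representation of $\pi_1(Y)$ there is $y\in Y(k)$ at which the Galois group of $k$ has the
same image as $\pi_1(Y)$.

\section{Classification of Picard lattices of surfaces}
\label{sec3}

First we explain where the condition on $l_2(S)$ comes from. Let $Y$ be a surface over an
algebraically closed field, and $S\subset S_Y$ a non-degenerate sublattice containing
$K_Y$. Then
\begin{equation}
b_2(Y)-\rk S\equiv l_2(S)\pmod 2.
\label{parity}
\end{equation}
Indeed, Noether's formula gives $b_2\equiv K_Y^2$, and Riemann--Roch gives
$x^2\equiv K_Y\cdot x$ for $x\in S$. The form on $S/2S$ is an orthogonal sum of its
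radical, which has dimension $l_2(S)$, of alternating planes, and of some number $s$
of non-isotropic lines. The vector $K_Y$ has a non-zero component on each of these lines.
So $K_Y^2\equiv s\equiv\rk S-l_2(S)$.

A surface $Y$ over $\overline{\bff}_p$ {\it satisfies the Tate conjecture} if $\rk S_Y$
equals the number of roots of unity among the eigenvalues of Frobenius on
$H^2(Y,\bq_\ell(1))$, for a model over a finite field. The other eigenvalues come in pairs
$\lambda\ne\lambda^{-1}$. For such $Y$ the number $b_2-\rk S_Y$ is therefore even, as is well
known. By \eqref{parity}, $l_2(S_Y)$ is even. We show that there is no further condition.

\begin{theorem}
Let $S$ be a hyperbolic lattice of rank $r\ge1$. There is a number $q_0(S)$ for which
the following holds.

{\rm (a)} Over every finite field $\bff_q$ with $q>q_0(S)$, there is a surface $X$ with
$\Pic X=S_X\cong S$. The surface $\overline X$ is simply connected, $K_X$ is ample, and
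$\Pic X$ has a basis of non-singular curves $D_1,\dots,D_r$.

{\rm (b)} If $l_2(S)$ is even, $X$ can be chosen so that also $\Pic\overline X=\Pic X$,
the surface $\overline X$ satisfies the Tate conjecture, and its Mori cone is generated
by $D_1,\dots,D_r$.

{\rm (c)} If $l_2(S)$ is odd, $S$ is not the Picard lattice of any surface over
$\overline{\bff}_p$ satisfying the Tate conjecture.
\label{th1}
\end{theorem}

\begin{proof}
Part (c) was proved above. In Steps 1--5 we construct a family of surfaces over $\bz$
whose Picard lattices contain $S$ primitively. In Steps 6--8 we find members with
no other classes.

\step{1}{There are a basis $d_1,\dots,d_r$ of $S$ and positive integers $t_1,\dots,t_r$
such that the vectors $y_i=\sum_{j\ge i}t_jd_j$ are pairwise orthogonal, $y_1^2>0$, and}
\begin{equation}
\frac1{y_1^2}+\dots+\frac1{y_r^2}>0,
\label{narrow}
\end{equation}
\begin{equation}
\text{\it no two consecutive numbers $t_i$ are even.}
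\label{odd}
\end{equation}

Start with $S_1=S$ and a vector $y_1$ of positive square. Given $y_i\in S_i$ with
$y_i^2\ne0$, let $S_{i+1}$ be its orthogonal complement in $S_i$. This lattice is negative
definite. Choose $d_i$ with $S_i=\bz d_i\oplus S_{i+1}$ as groups. Then
$y_i=t_id_i+y_{i+1}$ with $y_{i+1}\in S_{i+1}$ and
$$
t_i=y_i^2/(y_i\cdot d_i).
$$
We choose the sign of $d_i$ so that $t_i>0$. Adding $x\in S_{i+1}$ to $d_i$ preserves $t_i$
and changes $y_{i+1}$ by $-t_ix$. We use this freedom as follows.

Let $(\ ,\ )$ be the form of $S_i$ divided by the largest power of $2$ which divides all its
values. Call $y\in S_i$ {\it good} if either $(y,y)$ is odd, or all $(x,x)$ are even and
$(y,x)$ is odd for some $x\in S_i$. Good vectors exist, and the property depends only
on $y$ modulo $2S_i$.

If $y_i$ is good, then $t_i$ or $t_{i+1}$ is odd. Indeed, in the first case $t_i$ is odd.
In the second case $\rk S_i\ge2$, the number $(y_i,d_i)$ is odd, and $t_i$ is even. We have
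$$
(y_{i+1},y_{i+1})=t_i\bigl(t_i(d_i,d_i)-(y_i,d_i)\bigr),\qquad
(y_{i+1},d_{i+1})=-t_i(d_i,d_{i+1}).
$$
Thus $t_{i+1}$ divides the odd number $t_i(d_i,d_i)-(y_i,d_i)$.

Now take any good $y_1$ with $y_1^2>0$. For $i<r$, if $t_i$ is odd, choose $d_i$ so that
$y_{i+1}$ is good. Then, whatever the parity of $t_i$, add to $d_i$ a long vector of
$2S_{i+1}$ to get $|y_{i+1}^2|>ry_1^2$. This gives \eqref{narrow}. If $i$ were the least
index with $t_i$ and $t_{i+1}$ even, then $i=1$ or $t_{i-1}$ would be odd. So $y_i$ would be
good, a contradiction. This gives \eqref{odd}.

\medskip
Put $d_0=y_1$, $t_0=-1$ and $y_0=y_{r+1}=0$. Then $d_i=(y_i-y_{i+1})/t_i$ for
$0\le i\le r$. Hence $d_0,\dots,d_r$ form a chain:
\begin{equation}
d_i\cdot d_j=0\ \text{ if }|i-j|\ge2,\qquad
g_i:=d_{i-1}\cdot d_i=-\frac{y_i^2}{t_{i-1}t_i}>0.
\label{chain}
\end{equation}
The basis dual to $d_1,\dots,d_r$ is $d_i^\ast=t_i\sum_{1\le j\le i}y_j/y_j^2$.
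By \eqref{narrow}, all products $d_i^\ast\cdot d_j^\ast$ are positive. Consider the open cone
$$
\cc=\{x\in S\otimes\br\ |\ x\cdot d_i>0,\ 1\le i\le r\}.
$$
Its closure is generated by the $d_i^\ast$. It follows that
\begin{equation}
\text{non-zero vectors of }\overline\cc\text{ have positive coordinates in }
d_1,\dots,d_r.
\label{positive}
\end{equation}

\step{2}{Two more vectors.} Let $a=\sum\alpha_id_i$ and $b=\sum\beta_id_i$ belong to
$S\cap\cc$. The numbers $\alpha_i$, $\beta_i$, $a\cdot y_i$, $b\cdot y_i$ for $1\le i\le r$,
and $a\cdot b$, are positive. Put $\alpha_0=\beta_0=0$ and
$$
w_i=(t_i,\alpha_i,\beta_i)\in\bz^3,\qquad 0\le i\le r.
$$
Expanding $a$ in the orthogonal basis $y_1,\dots,y_r$, we get
\begin{equation}
a\cdot y_i=\Bigl(\frac{\alpha_i}{t_i}-\frac{\alpha_{i-1}}{t_{i-1}}\Bigr)y_i^2
=g_i(t_i\alpha_{i-1}-t_{i-1}\alpha_i),
\label{wron}
\end{equation}
and similarly for $b$. Call the pair $(a,b)$ {\it admissible} if, for $1\le i\le r$,
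$$
\gcd(t_i,\alpha_i)=\gcd(t_i,\beta_i)=1,\quad
\text{and the vector product } w_{i-1}\times w_i \text{ is primitive.}
$$

Take any $a\in S\cap\cc$ with $\alpha_i\equiv1\pmod{t_i}$ for $1\le i\le r$.
We claim that $(a,b)$ is admissible for all $b\in\cc$ in some coset of a sublattice of
finite index in $S$.

By \eqref{wron}, the last coordinate of $w_{i-1}\times w_i$ is $-a\cdot y_i/g_i$.
So only the finitely many primes $\ell$ dividing $\prod t_i(a\cdot y_i)$ impose conditions.
For each of them we choose $\beta_1,\dots,\beta_r$ modulo $\ell$ in turn. Since
$(t_i,\alpha_i)\not\equiv(0,0)$, at most one value of $\beta_i$ makes $w_i$ proportional to
$w_{i-1}$ modulo $\ell$. If $\ell\mid t_i$, we must also avoid $\beta_i\equiv0$. This leaves a
choice unless $\ell=2$ and $t_i$ is even. In that case $t_{i-1}$ is odd by \eqref{odd}, the
two vectors are never proportional, and we take $\beta_i\equiv1$. The claim follows from
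the Chinese remainder theorem.

\step{3}{The polytope.} Fix an admissible pair. Put $J=\{0,\dots,r+2\}$,
$d_{r+1}=a$, $d_{r+2}=b$, and
$$
v_i=-w_i\ \ (0\le i\le r),\qquad v_{r+1}=(0,1,0),\qquad v_{r+2}=(0,0,1).
$$
Note that $v_0,v_{r+1},v_{r+2}$ is the standard basis of $\bz^3$. By the definitions,
\begin{equation}
\sum_{j\in J}\langle m,v_j\rangle d_j=0\quad\text{for all } m\in\bz^3.
\label{gale}
\end{equation}
For $1\le i\le r+1$, define the lattice points
$$
P_i=\Bigl(\sum_{j<i}\alpha_j(b\cdot d_j),\ b\cdot y_i,\ 0\Bigr),\qquad
Q_i=\Bigl(\sum_{j<i}\beta_j(a\cdot d_j),\ 0,\ a\cdot y_i\Bigr).
$$
Thus $P_1=(0,b\cdot d_0,0)$, $Q_1=(0,0,a\cdot d_0)$ and $P_{r+1}=Q_{r+1}=(a\cdot b,0,0)$.
For $1\le i\le r$ we have
\begin{equation}
\begin{gathered}
P_{i+1}-P_i=(b\cdot d_i)(\alpha_i,-t_i,0),\qquad
Q_{i+1}-Q_i=(a\cdot d_i)(\beta_i,0,-t_i),\\
P_i-Q_i=g_i\,(w_{i-1}\times w_i).
\end{gathered}
\label{edges}
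\end{equation}
The first two formulas are immediate. In the third, the last two coordinates are given by
\eqref{wron}. The first coordinate of $P_i-Q_i$ is
$\sum_{j<i}\sum_s(\alpha_j\beta_s-\beta_j\alpha_s)\,d_j\cdot d_s$. The terms with $s<i$
cancel, and by \eqref{chain} only $(j,s)=(i-1,i)$ remains.

Put $c_i=\langle P_i,w_i\rangle$ for $1\le i\le r$, and $c_0=c_{r+1}=c_{r+2}=0$. Let
$\Delta$ be defined by $\langle m,v_j\rangle\ge-c_j$, $j\in J$. We determine its faces.

For $0\le i\le r$, the plane $\langle m,w_i\rangle=c_i$ is the graph $m_1=h_i(m_2,m_3)$ of an
affine function, with $h_0=0$. For $i\ge1$ it contains $P_i,P_{i+1},Q_i,Q_{i+1}$, by
\eqref{edges}. In the quadrant $m_2,m_3\ge0$, let $\Theta_i$ be the triangle with the vertices
$(0,0)$, $(b\cdot y_i,0)$, $(0,a\cdot y_i)$. Both legs of $\Theta_i$ decrease strictly with $i$.
The function $h_i-h_{i-1}$ vanishes on the hypotenuse of $\Theta_i$. By \eqref{wron}, its
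partial derivatives are $-a\cdot y_i/y_i^2$ and $-b\cdot y_i/y_i^2$. They are negative for
$i=1$ and positive for $2\le i\le r$. So, within the quadrant, $h_1\ge0$ exactly on
$\Theta_1$, and $h_i\le h_{i-1}$ exactly on $\Theta_i$ for $2\le i\le r$.

Therefore $h=\min(h_1,\dots,h_r)$ equals $h_i$ on $\Theta_i\setminus\Theta_{i+1}$, and it is
negative outside $\Theta_1$. It is concave, with the values $a\cdot b,0,0$ at the vertices of
$\Theta_1$. Hence $\Delta$ is the region $0\le m_1\le h$ over $\Theta_1$. This is a simple
lattice polytope with the following facets:
$$
\begin{gathered}
\Delta_0=[0,P_1,Q_1],\qquad \Delta_i=[P_i,P_{i+1},Q_{i+1},Q_i]\quad(1\le i\le r),\\
\Delta_{r+1}=[0,Q_1,\dots,Q_{r+1}],\qquad \Delta_{r+2}=[0,P_1,\dots,P_{r+1}].
\end{gathered}
$$
It contains the unit vectors, and admissibility is exactly the condition \eqref{unimod}.
By \eqref{edges}, the edge $\Delta_i\cap\Delta_j$ of any two adjacent facets has the lattice
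length $d_i\cdot d_j$. For non-adjacent facets, $d_i\cdot d_j=0$ by \eqref{chain}.

\step{4}{The surfaces.} Let $X=X_F$, $F\in B(k)$, be as in Section \ref{sec2}, for any field $k$.
By Step 3, $D_i\cdot D_j=d_i\cdot d_j$ for $i\ne j$. Choose $m$ with
$\langle m,v_i\rangle\ne0$, intersect $\dv x^m$ with $D_i$, and multiply \eqref{gale} by $d_i$.
Comparison gives $D_i^2=d_i^2$. Thus $d_i\mapsto D_i$, $1\le i\le r$, defines an isometric
embedding
$$
S\subset\Pic X.
$$
By \eqref{divisors} and \eqref{gale}, it sends $d_j$ to $D_j$ for every $j\in J$.
The ample class $X|_X$ and the canonical class lie in $S$. They are
$$
\xi(a,b)=\sum_{i=1}^rc_id_i,\qquad K=\xi(a,b)-a-b-\sum_{i=0}^rd_i.
$$
In particular, $\xi(a,b)\in\cc$ for every admissible pair. The map $\xi$ is bilinear, because
$c_i=t_i\sum_{j<i}\alpha_j(b\cdot d_j)+\alpha_i(b\cdot y_i)$.

Fix one admissible pair $(a^0,b^0)$. By Step 2 there are admissible pairs
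$a=\lambda(a^0+o(1))$, $b=\mu(b^0+o(1))$ with $\lambda,\mu\to\infty$. For them,
$K/\lambda\mu$ tends to $\xi(a^0,b^0)\in\cc$. From now on we fix an admissible pair with
$$
K\in\cc,\qquad \min(a\cdot b,\ a\cdot d_0,\ b\cdot d_0)\ge9.
$$
The second condition implies that
\begin{equation}
\text{the exponents of } x_1x_2x_3\,\varphi(x),\ \deg\varphi\le5,
\text{ are interior to }\Delta.
\label{big}
\end{equation}
The first condition implies that $K$ is ample. Indeed, by \eqref{positive}, $K$ is a positive
combination of $D_1,\dots,D_r$. It has positive degree on these curves, so $K^2>0$. Every
other curve meets one of them, since they support the ample divisor $\xi$. Now apply the
Nakai--Moishezon criterion.

\step{5}{For algebraically closed $k$ and every $F\in B(k)$, the surface $X$ is simply
connected and $\Pic X/S$ has no torsion.}

First let $k=\bc$. Under \eqref{pi1}, a small loop around $D_j$ goes to $v_j$. These vectors
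generate $\bz^3$, so $\pi_1(X)=1$. The Gysin sequence embeds $H^2(X,\bz)/S$ into
$H^2(X\setminus D,\bz)$. The latter group has no torsion, because
$H_1(X\setminus D,\bz)=\bz^3$.

Let $f$ be the smooth projective family of all $X_F$ over the irreducible scheme $B$. By
specialization, all its geometric fibres have trivial \'etale fundamental group. Over
$B[1/\ell]$, the sheaf $R^2f_\ast\bz_\ell(1)/(S\otimes\bz_\ell)$ is lisse, and by the
complex case it has no torsion. Suppose that $\ell\ne{\rm char}\,k$, $E\in\Pic X$ and
$\ell E\in S$. Then $\ell E\in S\cap\ell(S\otimes\bz_\ell)=\ell S$. So $E$ differs from an
element of $S$ by an $\ell$-torsion class, which is zero since $X$ is simply connected.

It remains to treat $p={\rm char}\,k>0$. Let $E$ be a divisor with
$pE-\sum n_jD_j=\dv\psi$. Then $d\psi/\psi$ is a regular section of $\Omega_X^1(\log D)$.
By \eqref{vanish} and \eqref{logseq}, it equals $\sum m_i\,dx_i/x_i$ for some $m\in k^3$.
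Its residue along $D_j$ is $\langle m,v_j\rangle=-n_j$. Hence $m\in\bff_p^3$. After dividing
$\psi$ by a monomial, which only changes the $n_j$, we have $d\psi=0$. So $\psi=\chi^p$ for a
rational function $\chi$. Then $E-\dv\chi$ is supported on $D$, and the class of $E$ lies in $S$.

By \eqref{vanish}, $\Pic X$ is finitely generated. We have shown that it has no torsion, so
$\Pic X=S_X$.

\step{6}{The fourth moment.} Let $\cv$ be the orthogonal complement to $S$ in
$R^2f_\ast\bq_\ell(1)$ over $B[1/\ell]$. Denote its stalk by $V$, and put $n=\dim V=b_2-r$.
Looking at a complex fibre, we get $n\ge2p_g>8$ from \eqref{big}. By \eqref{parity},
\begin{equation}
n\equiv l_2(S)\pmod2.
\label{npar}
\end{equation}
Let $k=\overline{\bq}$, or $k=\overline{\bff}_p$ with $p\ne\ell$. Let $G\subset O(V)$ be the
Zariski closure of the image of $\pi_1(B_k)$. It is reductive by (M1). We claim that
\begin{equation}
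\dim\,(V^{\otimes4})^G\le3.
\label{moment}
\end{equation}

First consider characteristic $p$. For $F\in B(\bff_q)$, let $\tau(F)$ be the trace of
Frobenius on $V$. By Step 5 and the Weil bounds,
$$
\#X_F(\bff_q)=q^2+(r+\tau(F))q+1,\qquad \#D(\bff_q)=(r+3)q+O(q^{1/2}),
$$
and $|\tau(F)|\le n$. For $x\in T(\bff_q)$ and any $F\in A(\bff_q)$, put $\eta_x(F)=1-1/q$ if
$F(x)=0$, and $\eta_x(F)=-1/q$ otherwise. Since $\#T(\bff_q)/q=q^2-3q+O(1)$, we obtain
$$
\tau(F)=q^{-1}\sum_x\eta_x(F)+O(q^{-1/2}),\qquad F\in B(\bff_q).
$$
Now let $F$ be uniformly distributed in $A(\bff_q)$. By \eqref{big}, its values at any four
distinct points of $T(\bff_q)$ are independent and uniform. Each $\eta_x$ has mean $0$, and its
second and fourth moments are at most $1/q$. So the mean of $(\sum\eta_x)^4$ is at most
$q^2+3q^4$. It follows that
$$
q^{-\dim A_k}\sum_{F\in B(\bff_q)}\tau(F)^4\le3+o(1),
$$
and (M1) gives \eqref{moment}.

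The top direct image with compact support of $\cv^{\otimes4}$ is a constructible sheaf on
$\Spec\bz[1/\ell]$. Its stalks are the spaces of geometric coinvariants, up to a twist.
Thus \eqref{moment} for large $p$ implies \eqref{moment} in characteristic $0$.

\step{7}{We have $G=O(V)$.}

First we find a reflection in $G$. Put $e=(1,1,1)\in T$ and $z_i=x_i-1$. By \eqref{big}, the
interior monomials suffice to prescribe at once the $3$-jet of $F$ at $e$ and its $1$-jet at
any other point of $T$. Consider the affine space of all $F\in A(k)$ with
$F\equiv z_1z_2+z_3^2$ modulo $(z)^4$. On this space, non-regularity at a point $x\ne e$ of a
$d$-dimensional orbit still means $d+1$ independent conditions. So the space contains some
$F_0$ which is regular outside $e$.

Choose $F_1\equiv1+z_3$ modulo $(z)^4$, and consider $F_0+uF_1$ over $k[[u]]$. At $e$ we split
off the non-degenerate form $z_1z_2$, which is possible in any characteristic. There remains
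$z_3^2+uz_3+u+O(z_3^4)$. By the Weierstrass preparation theorem, the equation becomes
$$
z_1z_2+z_3^2+\lambda z_3+\mu=0,\qquad\lambda\equiv\mu\equiv u\pmod{u^2}.
$$
The polynomial $z^2+\lambda z+\mu$ is Eisenstein and separable. So the generic point of this
family lies in $B$, and (M2) gives a reflection in the monodromy on $H^2$. It fixes $S$, hence
it is a reflection of $V$.

The rest is Larsen's alternative, cf.\ \cite{Katz}; we give the argument. Extend scalars to
$\bc$. By \eqref{moment}, the three summands of
$V\otimes V=\bc\oplus{\rm Sym}^2_0V\oplus\Lambda^2V$ are irreducible under $G$.
The Lie algebra of $G$ is a submodule of $\mathfrak{so}(V)=\Lambda^2V$. So either
$G\supset SO(V)$, and then $G=O(V)$, or $G$ is finite.

Suppose that $G$ is finite. It preserves a Euclidean real form of $V$, and $V$ is irreducible
because ${\rm Sym}^2V$ has only one invariant line. The reflections in $G$ generate a
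non-trivial normal subgroup $G_0$. Thus $V=\bigoplus V_i$, where the $V_i$ correspond to the
irreducible factors of the Coxeter group $G_0$ and are permuted by $G$. If there were several
factors, $\bigoplus{\rm Sym}^2V_i$ would be a submodule strictly between $\bc$ and
${\rm Sym}^2V$. So $G_0$ is irreducible. Since $n>8$, it has the type $A_n$, $B_n$ or $D_n$.
Its normalizer acts by signed permutations of the standard coordinates, and preserves the sum of
their fourth powers. This quartic is not a multiple of the square of the quadratic form.
Together with the three invariants of $O(V)$, it contradicts \eqref{moment}.

\step{8}{The choice of Frobenius.} Let $\varepsilon\in\{0,1\}$ be the parity of $l_2(S)$. By
\eqref{npar}, it is also the parity of $n$. Let $M$ be a common multiple of the orders of all
roots of unity of degree at most $n$ over $\bq$. Put
$$
\Omega=\{g\in O(V)\ |\ \det g=(-1)^\varepsilon,\
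\text{the eigenvalue $1$ of $g^M$ has multiplicity}\le\varepsilon\}.
$$
This set is Zariski open and stable under conjugation. It is non-empty, as one sees on a maximal
torus of $SO(V)$ multiplied by $(-1)^\varepsilon$. Suppose that $g\in\Omega$ has a rational
characteristic polynomial. If $\varepsilon=0$, no eigenvalue of $g$ is a root of unity.
If $\varepsilon=1$, then $-1$ is an eigenvalue, and it is the only one which is a root of unity.

Fix $\ell$, and let $R=\bff_p$ with $p\ne\ell$, or $R=\bz[1/\ell]$. Let $\Gamma$ be the image of
$\pi_1(B_R)$ in $O(V)(\bq_\ell)$. Let $\Gamma_0\subset\Gamma$ be the normal subgroup given by
the geometric generic fibre of $B_R\to\Spec R$. By Step 7, the Lie algebra of the compact
$\ell$-adic group $\Gamma_0$ is a non-zero ideal of the simple Lie algebra $\mathfrak{so}(V)$.
So $\Gamma_0$ is open, and it has finite index in $\Gamma$. Each of its cosets is Zariski dense
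in $O(V)$, and therefore meets $\Omega$. Since $\Omega$ is also $\ell$-adically open, there is
an open subgroup $\Gamma_1\subset\Gamma_0$, normal in $\Gamma$, such that every coset of
$\Gamma_0$ contains a coset of $\Gamma_1$ lying in $\Omega$.

Apply (M3) to the cover of $B_R$ with the group $\Gamma/\Gamma_1$. For $R=\bz[1/\ell]$ we first
invert finitely many primes, after which the geometric monodromy of every fibre is
$\Gamma_0/\Gamma_1$. This case gives one bound for $q$ which works in all but finitely many
characteristics. In each remaining characteristic $p$ we use $R=\bff_p$, with some $\ell\ne p$.
We obtain $q_0(S)$ such that for every $q>q_0(S)$ there is $F\in B(\bff_q)$ whose Frobenius lies
in $\Omega$. Its characteristic polynomial on $V$ is rational by the Weil conjectures.

Take $X=X_F$. The orthogonal complement to $S$ in $\Pic\overline X$ embeds into $V$, and
Frobenius acts on it with finite order. The number $1$ is not an eigenvalue on $V$.
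Hence the subgroup $\Pic X\subset\Pic\overline X$ has rank $r$, and $\Pic X=S$ by Step 5.
This proves (a).

If $\varepsilon=0$, no eigenvalue on $V$ is a root of unity. Hence $\Pic\overline X=S$, and
$\overline X$ satisfies the Tate conjecture. The class of an irreducible curve other than
$D_1,\dots,D_r$ lies in $\overline\cc$. By \eqref{positive}, it is a positive combination of
$D_1,\dots,D_r$. This proves (b).
\end{proof}

For an even lattice, $l_2(S)\equiv\rk S\pmod2$. So every even hyperbolic lattice of even rank
occurs over $\overline{\bff}_p$. So does every hyperbolic lattice of odd determinant.
By \eqref{parity}, the list of lattices with even $l_2(S)$ is complete for all surfaces over
$\overline{\bff}_p$ if and only if $\rk S_Y\equiv b_2(Y)\pmod2$ for all of them.

Over larger fields, the same family shows that the parity condition disappears.

\begin{theorem}
Let $k$ be a field which is not algebraic over a finite field, for example $\bq$ or $\bff_p(t)$.
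For every hyperbolic lattice $S$ there is a surface $X$ over $k$ with
$\Pic X=\Pic\overline X\cong S$, such that $\overline X$ is simply connected, $K_X$ is ample,
and the Mori cone is generated by non-singular curves forming a basis of $S$.
\label{th2}
\end{theorem}

\begin{proof}
The field $k$ contains $\bq$ or $\bff_p(t)$, and the N\'eron--Severi group does not change under
extensions of algebraically closed fields. So we may assume that $k$ is one of these two
Hilbertian fields. By Step 7 and (M4), there is $F\in B(k)$ for which the Galois image is
Zariski dense in $O(V)$. Then no open subgroup of the Galois group fixes a non-zero vector of
$V$. Every divisor class is fixed by an open subgroup. Thus $\Pic\overline X_F$ has rank $r$,
and it equals $S$ by Step 5. The other properties follow as in Theorem \ref{th1}.
\end{proof}

For an algebraic K3 surface, the definite lattices of \cite{Nik3} appear inside $h^\perp$, where
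$h$ is nef and $h^2>0$. There the curves orthogonal to $h$ generate only a root lattice. On
our surfaces they can generate any negative definite lattice, for example any Niemeier lattice,
including the Leech lattice.

\begin{theorem}
Let $N\ne0$ be a negative definite lattice and $k$ an algebraically closed field. There is an
isolated singular point of a hypersurface in $\mathbb A^3_k$ such that the exceptional curves of
its minimal resolution generate a lattice isomorphic to $N$.
\label{th3}
\end{theorem}

\begin{proof}
Take $S=\bz h\oplus N$ with $h^2=1$. The vector $h$ is good, so in Step 1 we can take $y_1=h$.
Then $t_1=1$, and $d_2,\dots,d_r$ is a basis of $N$. Take any $F\in B(k)$ and put $X=X_F$.

The vectors $v_1,v_{r+1},v_{r+2}$ form a basis of $\bz^3$. Let $\sigma$ be the cone which they
generate. For $2\le i\le r$,
$$
v_i=t_iv_1+(t_i\alpha_1-\alpha_i)v_{r+1}+(t_i\beta_1-\beta_i)v_{r+2}.
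$$
By \eqref{wron}, the ratios $\alpha_i/t_i$ and $\beta_i/t_i$ decrease strictly for $i\ge1$.
So these $v_i$ are interior to $\sigma$. By Step 3, the fan of $W$ is obtained from the complete
fan on $v_0,v_1,v_{r+1},v_{r+2}$ by subdividing $\sigma$. The corresponding morphism contracts
$W_2\cup\dots\cup W_r$ to the origin of the chart $\mathbb A^3$ of $\sigma$, and it is an
isomorphism elsewhere.

The image of $X$ in this chart is a hypersurface which is non-singular outside the origin.
The surface $X$ resolves it, with the exceptional curves $D_2,\dots,D_r$. Since $K_X$ is ample,
$X$ has no exceptional curves of the first kind. Hence the origin is singular and the resolution
is minimal.
\end{proof}

If a finite group acting on $S$ is prescribed too, as in \cite{Nik3}, further conditions are
needed. For example, the reflection $(x,y)\mapsto(x,-y)$ of
$\langle1\rangle\oplus\langle-1\rangle$ is not induced by an automorphism of any surface with this
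Picard lattice. Indeed, $K_X$ must be invariant, and by Riemann--Roch both its coordinates
are odd.

\section{Tables.}
\label{sec4}

Table 1 summarizes Theorems \ref{th1} and \ref{th2}. Only the entry marked by $\ast$ depends on
the Tate conjecture.

\begin{center}
Table 1: Existence of a surface over $k$ with a given hyperbolic lattice $S$.

\medskip
\begin{tabular}{|l|c||c|c|}
\hline
$k$ & condition & $l_2(S)$ even & $l_2(S)$ odd\\
\hline\hline
$\bff_q$, $q>q_0(S)$ & $S_X\cong S$ & yes & yes\\
\hline
$\bff_q$, $q>q_0(S)$, or $\overline{\bff}_p$ & $S_{\overline X}\cong S$ & yes & no $\ast$\\
\hline
$k\supset\bq$ or $k\supset\bff_p(t)$ & $S_X=S_{\overline X}\cong S$ & yes & yes\\
\hline
\end{tabular}
\end{center}

Table 2 illustrates Steps 1--3 for the lattice $U=\bz e_1+\bz e_2$, where $e_1^2=e_2^2=0$ and
$e_1\cdot e_2=1$. We take $y_1=e_1+e_2$ and $y_2=3(e_1-e_2)$, so that $(t_1,t_2)=(2,3)$. The pair
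$a=5d_1+7d_2$, $b=7d_1+10d_2$ is admissible, although it is smaller than Step 4 requires.
The vertices of $\Delta$ are
$$
(0,0,0),\quad(0,7,0),\quad(10,3,0),\quad(0,0,5),\quad(7,0,3),\quad(17,0,0),
$$
and $K=10(e_1+e_2)$. The genus of $D_j$ can be found by adjunction in $U$, or by counting interior
lattice points of $\Delta_j$. The two calculations agree.

\begin{center}
Table 2: Facets of $\Delta$ and curves $D_j$ for $S=U$.

\medskip
\begin{tabular}{|c||c|c|c|c|c|}
\hline
$j$ & $v_j$ & $c_j$ & $d_j$ & $D_j^2$ & genus\\
\hline\hline
$0$ & $(1,0,0)$ & $0$ & $e_1+e_2$ & $2$ & $12$\\
\hline
$1$ & $-(2,5,7)$ & $35$ & $-e_1+2e_2$ & $-4$ & $4$\\
\hline
$2$ & $-(3,7,10)$ & $51$ & $e_1-e_2$ & $-2$ & $0$\\
\hline
$3$ & $(0,1,0)$ & $0$ & $2e_1+3e_2$ & $12$ & $32$\\
\hline
$4$ & $(0,0,1)$ & $0$ & $3e_1+4e_2$ & $24$ & $48$\\
\hline
\end{tabular}
\end{center}

\end{document}
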